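\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fac}[Thm]{Fact}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\ret}{\operatorname{ret}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dKE}{d_{\rm KE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1} (#2).}

\begin{document}

\title[Collapse of canonically polarized manifolds]{Gromov-Hausdorff collapse of canonically polarized manifolds}
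\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Gromov-Hausdorff limits of canonically polarized manifolds of fixed dimension and volume, with their K\"ahler-Einstein metrics rescaled to diameter $1$. Every collapsed limit is a finite piecewise Euclidean polyhedron built from flags of log canonical centres, and we compute its metric exactly. This extends Odaka's theorem on Riemann surfaces to all dimensions and proves his precompactness conjecture.

For a one-parameter degeneration the limit is unique, and the diameter is asymptotic to an explicit multiple of $\log\log(1/|t|)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A projective manifold with ample canonical class has a unique K\"ahler metric with ${\rm Ric}=-g$. We write $\dKE$ for its distance. For curves of fixed genus, Odaka \cite[Theorem 2.4]{Od} showed that these metrics, rescaled to diameter $1$, subconverge to a smooth curve or to a metrized contraction of the dual graph of the stable limit. In the introduction to that paper he conjectured that precompactness holds in every dimension, and that the collapsed limits are dual complexes of the stable limits in a suitably generalized sense.

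In this paper we prove precompactness and identify all the collapsed limits up to isometry (Theorem \ref{main}, Corollary \ref{precompact}). There is no hypothesis on the singularities of the stable limit, or on the way the sequence approaches it.

The answer is simplest for a one-parameter degeneration $X_t\to X_0$. A log canonical centre $Z$ of $X_0$ has a \emph{source} in the sense of Koll\'ar \cite{Ko1}, namely a minimal stratum of a dlt model lying over $Z$. The spaces $(X_t,\dKE/\log\log|t|^{-1})$ converge to a complex of Euclidean simplices. Its vertices are the centres, including the components of $X_0$, and an edge from $Z'$ to $Z\supset Z'$ has length
\begin{equation}\label{edge}
\sqrt{\tfrac12\bigl(\dim Z+\dim{\rm Src}\,Z-\dim Z'-\dim{\rm Src}\,Z'\bigr)}.
\end{equation}
Up to weights, this is the orthoscheme metric of Brady-McCammond \cite{BM}.

Three lines of earlier work are close to ours.
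\begin{enumerate}
\item For normal crossing and toroidal degenerations there are explicit model metrics, due to Tian \cite{Ti} and Ruan \cite{Ru}, and Zhang \cite{Zh} found the pointed collapsed limits. Mandel \cite{Ma} constructed neck regions for surfaces, and Fu-Hein-Jiang \cite{FHJ} described certain smoothings of complex hyperbolic cusps by gluing.
\item For general degenerations, Song \cite{So} and Song-Sturm-Wang \cite{SSW} identified the non-collapsed pointed limits with the klt locus of the stable limit. Double logarithmic estimates for potentials are due to Di Nezza-Guedj-Guenancia \cite{DGG} and Tang \cite{Ta}.
\item Locally symmetric spaces of finite volume have polyhedral tangent cones at infinity (see \cite{JM}).
\end{enumerate}

No model metric is available in general, so we proceed indirectly. In \S\ref{sec:est} we determine the potential up to a bounded error. This gives the sharp upper bound for distances. For the lower bound, we show in \S\ref{sec:split} that the potential splits asymptotically into a sum, with one term for each order of magnitude of the logarithmic distances to the centres. Each term approximately solves a Monge-Amp\`ere equation over a valued field. With finitely many exceptions the field is trivially valued, so the equation has a scaling symmetry, and this forces a sharp gradient bound. The proofs are completed in \S\ref{sec:proof}, and \S\ref{sec:ex} contains examples.

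We borrow the use of uniform Skoda estimates and of non-archimedean solutions from Y.~Li's work on Calabi-Yau degenerations \cite{Li1,Li2}. Our volume asymptotics follow Boucksom-Jonsson \cite{BJ1}, and the variational method is that of \cite{BFJ}. Bounding volumes of balls through an auxiliary Monge-Amp\`ere equation is an idea of \cite{GPSS}.

We work over $\C$, with $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.

\section{The limit polyhedra}

\subsection{Models and centres}

Let $f\colon\cX\to B$ be a family of stable varieties \cite{Ko3} whose general fibre is smooth of dimension $n$.

\begin{Fac}[Semistable reduction \cite{ALT}]\label{ALT}
After a projective alteration of $B$, there are a projective birational morphism $p\colon\cY\to\cX$ and simple normal crossing divisors $S=\sum S_\alpha\subset\cY$ and $D\subset B$ as follows. The varieties $\cY$ and $B$ are smooth. The divisor $S$ contains the exceptional locus, and the preimages of $D$ and of any prescribed proper closed subset. In suitable local coordinates, each equation $t_b$ of a component of $D$ is a product $\prod_{\alpha\in I_b}z_\alpha$ of equations of the $S_\alpha$, the sets $I_b$ are disjoint, and the other coordinates of $B$ are coordinates of $\cY$.
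\end{Fac}

We take $X_t$ to be smooth for $t\notin D$. Fix $0\in B$ and replace $B$ by a small affine \'etale neighbourhood, with $D=\{t_1\cdots t_e=0\}$.

A \emph{stratum} is $\cY$ or a component $W$ of an intersection $\bigcap_{\alpha\in J(W)}S_\alpha$. It maps onto a stratum $B_W$ of $B$ with reduced fibres $W_t$, which are smooth over the open stratum $B_W^\circ$. Its Stein factorization over $B_W$ is therefore \'etale, and we may assume that the fibres are connected.

The pair $(\cX,f^*D)$ is log canonical \cite{Ko3}. Let $A_\alpha\ge0$ be the log discrepancy of $S_\alpha$. Call $W$ \emph{essential} if $A_\alpha=0$ for all $\alpha\in J(W)$. A \emph{centre} is the image $Z$ of an essential stratum, so $\cX$ is a centre. A \emph{source} of $Z$ is a minimal essential stratum with image $Z$.

\begin{Fac}[{\cite{Am}, \cite[Theorem 10, Corollary 11, Proposition 14]{Ko1}, \cite{Ko2}}]\label{Kollar}
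\leavevmode
\begin{enumerate}
\item The scheme-theoretic intersection of two unions of centres is a reduced union of centres.
\item Let $W$ be essential, with Stein factorization $W\to\bar W\to\cX$. Every component of the preimage of a centre in $\bar W$ is the image of an essential stratum contained in $W$.
\item Any two sources of $Z$ are birational over $Z$, compatibly with Poincar\'e residues. This also holds after \'etale base change on $\cX$.
\end{enumerate}
\end{Fac}

The references use dlt models. A $(K_\cY+S)$-minimal model program over $\cX$ produces one without changing the general points of the essential strata.

For a centre $Z$ with source $W$, put $B_Z=B_W$ and
\[
d(Z)=\dim Z-\dim B_Z,\qquad s(Z)=\dim W-\dim B_Z.
\]
Add coordinate hyperplanes of $B$ to the boundary one at a time and apply (1). This shows that every fibre $Z_t$ is reduced of pure dimension $d(Z)$. It is irreducible for $t\in B_Z^\circ$. Both $d$ and $s$ are monotone under inclusion, the latter by (2). For $1\le l\le n$ put
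\[
N_l=\bigcup_{d(Z)<l}Z,\qquad N_{n+l}=\bigcup_{s(Z)<l}Z .
\]
All these sets lie in $N_n$, the union of the non-klt loci of the fibres.

By adjunction, the log canonical centres of $X_t$ and their sources are the $Z_t$ and $W_t$ with $t\in B_Z^\circ$. So the $N_m$ are defined fibrewise and commute with base change. After blowing them up and applying Fact \ref{ALT} again, we may assume that each $p^{-1}(N_m)$ is a union of components of $S$.

Distinct centres with the same $d$ and the same base stratum meet only in centres where one of the two is smaller. Hence the smallest centre containing $p(y)$ is constant as $y$ runs over an open stratum. We call it the \emph{hull} of the stratum. In particular each $p^{-1}(Z)$ is a union of strata.

\subsection{The main theorem}

Attach the cube $[0,1]^{J(W)}$ to each stratum $W$. For $W'\supset W$, identify the cube of $W'$ with the face where the other coordinates vanish. For $\ell\in[0,1]^e$, let $\Delta(\ell)$ be the subset of this complex given by
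\[
\max_{\alpha\in I_b}\xi_\alpha=\ell_b\qquad(1\le b\le e).
\]
For $\xi$ in the cube of $W$ and $0<c\le1$, let $W_c(\xi)\supset W$ be the stratum cut out by the $\alpha$ with $\xi_\alpha\ge c$. Define $\bar v\colon\Delta(\ell)\to[0,1]^{2n}$ by
\[
\bar v_m(\xi)=\sup\{c: p(W_c(\xi))\subset N_m\},\qquad\sup\emptyset=0.
\]
Subdivide source and target by the hyperplanes where two coordinates agree or one coordinate equals some $\ell_b$. Then $\bar v$ maps each cell affinely onto a cell.

\begin{Def}
The polyhedron $\Gamma(\ell)$ is obtained from $\Delta(\ell)$ by contracting each connected component of each fibre of $\bar v$. It is a finite complex of dimension at most $n$, and $\bar v$ embeds each of its cells. We give it the length metric induced by $\frac12\sum_m d\bar v_m^2$.
\end{Def}

Embed $\cX$ in $B\times\PP^N$ by a multiple of $K_{\cX/B}$. For a closed subset $Z$ cut out by forms $P_\beta$, put
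\[
\rho_Z=C-\log\sum_\beta\frac{|P_\beta|^2}{\|x\|^{2\deg P_\beta}},
\]
with $C$ large. Write $\rho_m=\rho_{N_m}$, $v_m=\log\rho_m$, $v=(v_1,\dots,v_{2n})$ and $T(t)=\max_{X_t}v_n$. Thus $T(t)$ is, up to a bounded error, the double logarithm of the inverse distance from $X_t$ to $N_n$.

\begin{Thm}\label{main}
Let $t_i\to0$ in $B\setminus D$, and let $T_i\to\infty$ with $T_i\ge T(t_i)-O(1)$. Suppose that
\[
\min\bigl(1,\ T_i^{-1}\log\log|t_{i,b}|^{-1}\bigr)\longrightarrow\ell_b\qquad(1\le b\le e).
\]
Then $(X_{t_i},\dKE/T_i)$ converges to $\Gamma(\ell)$ in the Gromov-Hausdorff sense. Every $\ell\in[0,1]^e$ occurs in this way.
\end{Thm}

\begin{Cor}\label{precompact}
Canonically polarized manifolds of fixed dimension and volume, rescaled to diameter $1$, form a Gromov-Hausdorff precompact set. Suppose that a convergent sequence has stable limit $X_0$. If $X_0$ is klt, the metric limit is the rescaled K\"ahler-Einstein space $X_0$. Otherwise it is a polyhedron $\Gamma(\ell)$, rescaled to diameter $1$.
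\end{Cor}

\begin{Cor}\label{onepar}
Suppose that $B$ is a curve and $X_0$ is not klt. As $t\to0$, the spaces $(X_t,\dKE/\log\log|t|^{-1})$ converge to $\Gamma=\Gamma(1)$, and
\[
\diam(X_t,\dKE)\sim\diam(\Gamma)\,\log\log|t|^{-1}.
\]
The vertices of $\Gamma$ are the log canonical centres of $X_0$. Each cell is a Euclidean simplex whose vertices form a chain, and the edge lengths are \eqref{edge}.
\end{Cor}

\section{Estimates up to bounded error}\label{sec:est}

Let $\omega_0\in c_1(K_{\cX/B})$ be the Fubini-Study form and $\nu$ the corresponding volume form on $X_t$. The K\"ahler-Einstein metric has K\"ahler form $2\pi\omega$, where
\[
\omega=\omega_0+dd^c\varphi,\qquad\omega^n=e^\varphi\nu .
\]
Put $F=\sum_mv_m$, $\theta=\omega_0-dd^cF$ and $\mu_0=e^{-F}\nu$. We have $dd^c\rho_Z\le C\omega_0$ and $\rho_Z$ is large. Hence $\theta\ge\omega_0/2$, and $C\theta$ dominates $dv_m\wedge d^cv_m$ and $\pm dd^cv_m$. We shall show that $\varphi+F$ is bounded.

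\subsection{Scales and boxes}

Consider a sequence $x=(x_i)$ with $x_i\in X_{t_i}$ and $t_i\to0$. We take limits along a fixed non-principal ultrafilter and omit the index $i$. A bound that holds for every sequence holds uniformly. The symbols $\lesssim$, $\asymp$, $\ll$ compare sequences.

The numbers $1$ and $\rho_Z(x)$, $Z\neq\cX$, fall into finitely many orders of magnitude
\[
1=R_0\ll R_1\ll\dots\ll R_k.
\]
Say that $Z$, $m$ or $b$ has \emph{level} $j$ if $\rho_Z(x)$, $\rho_m(x)$ or $L_b=-\log|t_b|^2$ is $\asymp R_j$. In that case put $\lambda_Z=\rho_Z/R_j$ and $\lambda_m=\rho_m/R_j$.

By \L ojasiewicz's inequality, $\min(\rho_Z,\rho_{Z'})\asymp\rho_{Z\cap Z'}$. So there is a smallest centre $Z_j$ with $\rho_{Z_j}(x)\gg R_j$, and $Z_0\subsetneq\dots\subsetneq Z_k=\cX$. Put
\begin{gather*}
d_j=d(Z_j),\quad\delta_j=d_j-d_{j-1},\quad\sigma_j=s(Z_j)-s(Z_{j-1}),\quad a_j=\delta_j+\sigma_j,\\
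V_j=R_1^{-\delta_1}\cdots R_j^{-\delta_j},\qquad G_j=R_1^{\sigma_1}\cdots R_j^{\sigma_j}.
\end{gather*}
For $j\ge1$, exactly $a_j$ indices $m$ have level $j$, and $\delta_j$ of these are at most $n$.

Let $t^j$ be $t$ with the $t_b$ of level $>j$ set to zero, and let $X^j$ be the fibre of $Z_j$ over $t^j$. The \emph{box} $Q^j(r)\subset X^j$ is given by $|\log\lambda_Z|<r$ for all $Z$ of level $\le j$. We drop the index when $j=k$. Thus $X^k=X_t$, and $e^{-F}\asymp V/G$ on each $Q(r)$.

Every positive level contains some $m$ or $b$, because $Z_{j-1}\ne Z_j$. This holds for all sequences, so each $\log\rho_Z$ is uniformly close to $0$, to some $v_m$, or to some $\log L_b$. Consequently
\begin{equation}\label{proper}
\text{a point of any box at which }|v-v(x)|\le r\text{ lies in }Q(r+C).
\end{equation}

In a chart of $\cY$ put $y_\alpha=-\log|z_\alpha|^2$. Since $p^{-1}(Z)$ is a union of strata,
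\begin{equation}\label{monomial}
\rho_Z\asymp1+\max_{p(W)\subset Z}\ \min_{\alpha\in J(W)}y_\alpha .
\end{equation}
On $X_t$ we have $\sum_{I_b}y_\alpha=L_b$. In each $I_b$ we eliminate one \emph{dependent} coordinate, normally the one with largest $y_\alpha$. The $n$ remaining fibre coordinates are \emph{free}. Up to a smooth positive factor, $\nu$ is $e^{-\sum A_\alpha y_\alpha}$ times Lebesgue measure in the free coordinates, with each free boundary coordinate replaced by its logarithm. Balls, distances and translations in these coordinates are called \emph{logarithmic}.

For a source $W$ of $Z_j$, the residue of $\nu$ is a measure $\nu_W$ of the same form on $W_{t^j}$. Put $\nu^j=p_*\nu_W$. By Fact \ref{Kollar}(3), $\nu^j$ is independent of $W$, and the components of a general fibre of $W_{t^j}\to X^j$ have equal mass. (This follows first for general base points, and then for all of $B_W^\circ$ by continuity.)

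A closed positive current is \emph{bounded} if it equals $C\omega_0+dd^c\psi$ with $|\psi|\le C$. A \emph{test function} is supported in a box and is a difference of two such $\psi$ on a larger box. Its \emph{size} is a bound for $C$ and the radius. Test functions are stable under products, maxima and composition with smooth functions vanishing at $0$.

For large $C$ the form $\beta_j=CR_j^{-1}\omega_0+dd^c\sum_{Z\text{ of level }j}e^{-\lambda_Z}$ is semipositive. Let $\chi$ be a cutoff function of these $\lambda_Z$, and let $\psi\ge0$ be bounded and plurisubharmonic (psh). By Cauchy-Schwarz,
\begin{equation}\label{cutoff}
\begin{gathered}
d\chi\wedge d^c\chi,\ \pm dd^c\chi\ \le\ C\beta_j,\\
dd^c(\chi^2\psi^2)\ge-C\beta_j,\qquad dd^c\bigl(\chi^2(\psi+\psi^2)\bigr)\ge\chi^2dd^c\psi-C\beta_j .
\end{gathered}
\end{equation}
The same holds for cutoff functions of $v$, with $\theta$ in place of $\beta_j$. This allows us to localize and extend bounded currents.

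\subsection{Masses of boxes}

Choose linear forms $x_0,\dots,x_n$ by projecting successively from general points, and put $\pi_l=[x_0:\dots:x_l]$. Each map $Z\to B_Z\times\PP^{d(Z)}$ is finite. It is \'etale over the general point of $\{0\}\times\PP^{d(Z)}$, because the fibre is reduced. So we can choose forms $\Phi_l(t;x_0,\dots,x_l)$, monic in $x_l$, that vanish on $N_l$ and on the branch loci of all $Z$ with $d(Z)=l$.

\begin{Lem}\label{mass}
Let $Y\subset X^j$ have dimension $c$ and bounded degree. A product of $c$ bounded currents on $Q^j(r+1)$ has mass at most $C/(\rho_1\cdots\rho_c)(x)$ on $Y\cap Q^j(r)$. For $Y=X^j$ this bound is $CV_j$, and for $j\ge1$ the part where $|\Phi_{d_{j-1}}|\le e^{-\eps R_j}$ has mass $o(V_j)$.
\end{Lem}

\begin{proof}
Work near a limit point of the box. By \eqref{cutoff} we may assume that the currents are bounded on a fixed neighbourhood of it. Dehomogenize, and replace $\Phi_1,\dots,\Phi_{d_0}$ by a system of parameters of $\PP^{d_0}$ at the image point. Then $(\Phi_1,\dots,\Phi_{d_j})$ maps a neighbourhood properly to a fixed polydisc, say the unit one.

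The function $g=\max_l\rho_l(x)^{-1}\log|\Phi_l|^2$ is at most $-c'<0$ on the nearby part of the box. The Chern-Levine-Nirenberg inequality bounds the mass by $C\int_Y(dd^c\max(g,-c'))^c$. Since $g$ has logarithmic growth of order $1/\rho_l(x)$ in $\Phi_l$, B\'ezout's theorem on $(\PP^1)^{d_j}$ gives the bound. For the last assertion, keep $\Phi_{d_{j-1}}$ among the parameters if it vanishes at the limit point, and give it the weight $1/R_j$.
\end{proof}

\begin{Lem}\label{volume}
We have $\nu^j(Q^j(r))\le CG_j$. For $j\ge1$, all but a mass $C(\eps+e^{-cA}+o(1))G_j$ comes from points of $W_{t^j}$ where the non-essential $y_\alpha$ are at most $A$ and the coordinates with $y_\alpha\ge\eps R_j$ cut out a source of $Z_{j-1}$.
\end{Lem}

\begin{proof}
The factor $e^{-\sum A_\alpha y_\alpha}$ allows us to integrate out the non-essential free coordinates, and every group $I_b$ whose dependent coordinate is non-essential. It also gives the error $e^{-cA}$.

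Order the remaining free boundary coordinates as $y_{(1)}\ge y_{(2)}\ge\cdots$. The first $l$ of them, with their dependent coordinates, cut out an essential stratum of relative dimension $s(Z_j)-l$. Hence $y_{(l)}\lesssim\rho_{n+s(Z_j)-l+1}$. The product of these bounds is $\lesssim G_j$, and we gain a factor $\eps+o(1)$ unless $y_{(\sigma_j)}\ge\eps R_j$.

In the remaining case, the coordinates with $y_\alpha\ge\eps R_j$ cut out an essential stratum over $B_{Z_{j-1}}$ of relative dimension at most $s(Z_{j-1})$. Its image contains $Z_{j-1}$. By Fact \ref{Kollar}(2) it contains a source of $Z_{j-1}$, and by dimension it equals that source.
\end{proof}

Let $U$ be a small ball in $\PP^N$ around $\lim x$.

\begin{Lem}\label{subsol}
Let $E\subset Q(r)\cap U$ be a Borel set with $\mu_0(E)=\vartheta V>0$. There is a psh function $h$ on $X_t\cap U$ with $|h|\le C$ and $(dd^ch)^n\ge\vartheta^{-1/2}1_E\,\mu_0$.
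\end{Lem}

\begin{proof}
General affine coordinates give a map $\pi\colon X_t\cap U\to(\PP^1)^n$. Write $\rho_l$ for $\rho_l(x)$, and let $\varpi=\sum_l\rho_l^{-1}\omega_{\PP^1,l}$, which has volume $\asymp V$. We claim that every $\varpi$-psh function $\psi$ with $\sup\psi=0$ satisfies
\begin{equation}\label{skoda}
\int_{Q(r)\cap U}e^{-c\,\psi\circ\pi}\,\nu\le CG.
\end{equation}

Let $\psi_l$ be the supremum of $\psi$ over the last $n-l$ variables. In the $l$-th variable, $\rho_l(\psi_l-\psi_{l-1})$ is $\omega_{\PP^1}$-psh with supremum $0$. So $E_l=\{\psi_l-\psi_{l-1}<-A\}$ has measure at most $Ce^{-A\rho_l/2}$ in a bounded part of $\C^l$. It suffices to show that its preimage has $\nu$-measure at most $Ce^{-cA}G$.

Discard the points where some non-essential $y_\alpha$ exceeds $\eps A$. This costs $Ce^{-c\eps A}G$. Let $J_l$ be the logarithmic norm of $dx_1\wedge\dots\wedge dx_l$. Its supremum over a logarithmic ball of fixed small radius extends to a continuous semialgebraic function of the centre of the ball, on the whole chart of $\cY$. At a point of an open stratum $W$ the ball becomes an open subset of a fibre of $W$. So this function vanishes only on $p^{-1}(N_l)$ and on the non-essential divisors. By \L ojasiewicz's inequality, $\sup J_l\ge e^{-C(1+\eps A)\rho_l}$ on each remaining ball.

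By the Remez inequality for algebraic functions of bounded degree \cite{Br}, $J_l\ge e^{-\eps A}\sup J_l$ outside a fraction $Ce^{-c\eps A}$ of the ball. By the coarea formula, the preimage of $E_l$ fills at most a fraction $Ce^{-A\rho_l/2+C(1+\eps A)\rho_l}$ of the rest. Taking $\eps$ small and using Lemma \ref{volume}, we obtain \eqref{skoda}.

The measure $V^{-1}(\vartheta^{-1/2}\pi_*(1_E\mu_0)+\varpi^n)$ has mass $\asymp1$. By Cauchy-Schwarz it satisfies a uniform exponential estimate like \eqref{skoda}. By \cite[Theorem A]{DGG}, the solution of the Monge-Amp\`ere equation in the class of $\varpi$ for this measure, normalized, is bounded in terms of the constants of that estimate. Pull it back, add a local potential of $\varpi$, and multiply by a constant.
\end{proof}

\subsection{The potential}

\begin{Lem}\label{harnack}
Let $\psi$ be continuous and psh on $X_t\cap U$, bounded above on each box, with $\psi(x)$ bounded below. Then $\psi\ge-C$ on a subset of some box that has $\nu$-measure at least $cG$.
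\end{Lem}

\begin{proof}
Call a point of a box \emph{good} if $\psi$ is bounded below there, as a sequence.

\step{1}{Short paths}
Let $R=R_j$ with $j\ge1$. Let $\gamma$ be a semialgebraic path of bounded complexity in a chart and in a box. Suppose that each $y_\alpha$ varies by $O(R)$ along $\gamma$, and that $p(\gamma)$ has diameter at most $e^{-cR}$. Let $A$ be large. We claim that if there is a good point at logarithmic distance $O(e^{-AR})$ from one end, then the same is true of the other end.

Take a cutoff function $\chi$ of the $\lambda_Z$ of level $\ge j$ and of $R^{-1}\log{\rm dist}(\cdot,p(\gamma(0)))$, equal to $1$ near $\gamma$. The $\rho_Z$ of lower level are nearly constant on its support, so the support lies in a box. Normalize $\psi\le0$ there and put $g=\log(1-\psi)$. Then $dg\wedge d^cg\le-dd^cg$. On any algebraic curve of bounded degree, integration by parts and the first line of \eqref{cutoff} give
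\begin{equation}\label{energy}
\int\chi^2dg\wedge d^cg\le4\int d\chi\wedge d^c\chi\le C/R.
\end{equation}

Rescale the boundary coordinates so that their moduli lie in $[e^{-CR},e^{CR}]$ along $\gamma$. Subdivide so that $\gamma$ is parametrized by its fastest coordinate $z$. The complex Zariski closure of $\gamma$ is a curve of bounded degree. In the $z$-plane, mark the two ends, the branch values, and the zeros and poles of the boundary coordinates and of the components of $p-p(\gamma(0))$. Omit the parts of $\gamma$ within $e^{-A'R}$ of a marked point, where $A'\gg A$.

Cover the rest by discs whose radii are a small fixed fraction of their distance to the marked points. This gives boundedly many chains of $O(R)$ discs, with bounded multiplicity, in which consecutive discs overlap in a definite proportion. The listed functions have bounded valence, so they vary by factors close to $1$ on each disc. Hence the discs lift to the region $\chi=1$.

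By \eqref{energy}, the Poincar\'e inequality on each disc and Cauchy-Schwarz, the means of $g$ on the two end discs of a chain differ by $O(1)$. The same holds for all logarithmic translates of the curve by $O(e^{-AR})$. Average over the translates. The end discs and the omitted parts are much smaller than $e^{-AR}$. So the mean value inequality on logarithmic balls carries the lower bound for $\psi$ from one chain to the next. This proves the claim.

\step{2}{Decreasing coordinates}
The maximum of $\psi$ over the arguments of the boundary coordinates is a convex function of $y$. Suppose that a segment in $y$-space starts at a good point, and stays in a box when prolonged backwards by a fixed fraction of its length. Then there is a good point over its other end. By \eqref{monomial}, we may use this first to make all $y_\alpha\lesssim R_k$.

\step{3}{Reaching the sources}
We find, by descending induction on $j$, a good point with the following property. For every $j'\ge j$, the coordinates with $y_\alpha\gg R_{j'}$ cut out a source of $Z_{j'}$ and satisfy $y_\alpha\gtrsim R_{j'+1}$. Step 2 gives the case $j=k$.

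Suppose we have such a point for some $j\ge1$, near the source $W$ of $Z_j$. Setting the coordinates with $y_\alpha\gtrsim R_j$ to zero gives a point $\bar x\in W$ with hull $Z_{j-1}$. By Fact \ref{Kollar}(2), the connected fibre of $W\to\bar W$ through $\bar x$ meets a source $W'\subset W$ of $Z_{j-1}$. Join $\bar x$ to $W'$ in this fibre by a path of bounded complexity.

Cut the path into boundedly many pieces, each in a chart, on which every boundary coordinate stays either above or below $e^{-\eps R_j}$ in modulus. Lift each piece to $X_t$ as follows. Give the coordinates defining $W$ their initial moduli, and the other small coordinates the modulus $e^{-\eps R_j}$. Then adjust one small coordinate in each $I_b$ of level $\ge j$, taking the smallest one if the level is $>j$. Join the good point and the successive lifts by changing coordinates one at a time. All these paths stay within $e^{-cR_j}$ of $p(\bar x)$, and they stay in a box by \eqref{monomial}.

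Step 1 now gives a good point at which the coordinates defining $W'$ in $W$ have $y_\alpha\asymp R_j$. By Step 2, decrease the coordinates not defining $W'$ to at most $CR_{j-1}$, with $C$ large. For this, choose the dependent coordinates of level $\ge j$ among those defining $W'$. This completes the induction.

When $j=0$, exactly $\sigma_{j'}$ free coordinates have $y_\alpha\asymp R_{j'}$ for each $j'\ge1$, and the non-essential $y_\alpha$ are bounded. Let the large free $y_\alpha$ vary by a small fixed fraction, with arbitrary arguments, and let the other free coordinates vary in a small ball. This region has measure $\asymp G$. By the mean value inequality and convexity in $y$, the mean of $\psi$ over it is bounded below. The lemma follows.
\end{proof}

\begin{Prop}\label{potential}
The function $w=\varphi+F$ is uniformly bounded.
\end{Prop}

\begin{proof}
We have $(\theta+dd^cw)^n=e^w\mu_0$. Let $x$ be a minimum point of $w$, and put $q=|v-v(x)|^2+|\cdot-x|^2$. Apply Lemma \ref{subsol} to the region $q<c$ in a large box, using \eqref{proper}. For $\eps'\ll\eps\ll1$, the set where $w+\eps q-\eps'h$ is within $\eps'$ of its minimum is relatively compact in this region. The comparison principle on this set gives $c\,\eps'^{\,n}\le e^{w(x)+1}$.

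Now let $x$ be a maximum point. Apply Lemma \ref{harnack} to $\varphi-\varphi(x)$ plus a local potential of $\omega_0$. It shows that $\{w>w(x)-C\}$ has $\omega^n$-mass at least $ce^{w(x)}V$ in some box. On this set $\omega$ equals the bounded current $\theta+dd^c\max(w,w(x)-C)$. By Lemma \ref{mass} the mass is at most $CV$.
\end{proof}

\begin{Prop}\label{coarse}
We have $|v(x)-v(x')|\le C(1+\dKE(x,x'))$. The unit ball around $x$ has volume $\asymp V$. A connected set on which $v$ oscillates by at most $1$ has bounded diameter.
\end{Prop}

\begin{proof}
The Chern-Lu inequality and the maximum principle, applied to $\log{\rm tr}_\omega\omega_0-Cw$, give $\omega_0\le C\omega$. Hence $\Delta\rho_m\le C$ and $|\Delta\varphi|\le C$.

On a unit ball, the weak Harnack inequality bounds each $v_m$ below by its mean minus $C$. By Proposition \ref{potential}, $\varphi$ is then at most its mean plus $C$. Harnack's inequality bounds the oscillation of $\varphi$ on the half ball. Hence that of $F$ is bounded, and so is that of each $v_m$. This proves the first assertion.

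A metric ball $E$ of small fixed radius around $x$ therefore lies in a box and in $U$. The function $h$ of Lemma \ref{subsol} satisfies $\Delta h\ge c\,\vartheta^{-1/2n}$ on $E$, by the arithmetic-geometric mean inequality for bounded psh functions \cite{Di}. Since ${\rm Ric}=-g$, there is a cutoff function on $E$ with bounded Laplacian. Integrating against it and using volume doubling gives $\vartheta\ge c$. The upper bound for the volume is Lemma \ref{mass}. So a box contains only boundedly many disjoint unit balls, which gives the last assertion.
\end{proof}

\section{Splitting of the potential}\label{sec:split}

Call an order of magnitude $R\gg1$ \emph{special} if $-\log|P(t)|\asymp R$ for some regular function $P$ on $B$. Each special order is a jump in the chain of prime ideals $\{P:-\log|P(t)|\gtrsim R\}$. So there are at most $\dim B$ of them, and they depend only on the sequence $t_i$. A level $j\ge1$ is \emph{ordinary} if $R_j$ is not special.

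Let $\Pi_x$ be the orthogonal projection of $\mathbb R^{2n}$ onto the vectors that are constant on each ordinary level and zero on the other levels. The aim of this section is the following estimate.

\begin{Prop}\label{lipschitz}
For each sequence $x$ there is a constant $C$ such that every sequence $x'$ at bounded distance from $x$ satisfies
\[
\lim|\Pi_x(v(x)-v(x'))|\le\sqrt2\,\lim\dKE(x,x')+C.
\]
\end{Prop}

\subsection{The equation at one level}

Fix $j\ge1$ and write $R=R_j$, $d=d_{j-1}$, $\delta=\delta_j$. Consider complex sequences $c$ of size $e^{O(R)}$, with the seminorm given by $\log|c|=\lim R^{-1}\log|c_i|^2$. The quotient by its kernel is a complete algebraically closed non-archimedean field $\cH$. Let $\kappa\subset\cH$ be the closed subfield generated by $t^j$ and a countable field of definition of our data. It is trivially valued if $j$ is ordinary.

Let $K$ be the completion of $\kappa(u_1,\dots,u_d)$ for the Gauss norm. Let $\Sigma_j$ be the linear section $\{x_l=u_lx_0:l\le d\}$ of the fibre of $Z_j$ over $K$. It is geometrically reduced of dimension $\delta$, and geometrically integral if $\delta>0$, by Bertini's theorem. In its Berkovich analytification, let $\Omega_j(r)$ be given by $|\log\lambda_Z|<r$ for all $Z$ of level $j$.

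An \emph{FS function} of degree $\Lambda$ on $\Sigma_j^{\rm an}$, and its complex \emph{lift}, are
\begin{equation}\label{FS}
\max_\beta\Bigl(c_\beta+\frac1m\log\frac{|P_\beta|}{\|x\|^{m\Lambda}}\Bigr)
\qquad\text{and}\qquad
\frac1{mR}\log\sum_\beta e^{mRc_\beta}\frac{|P_\beta|^2}{\|x\|^{2m\Lambda}}.
\end{equation}
Here the $P_\beta$ are forms of degree $m\Lambda$ without common zero. Approximate their coefficients, clear the denominators in $u$, and take the maximum with a very negative constant. This leaves the function unchanged on $\Omega_j(r)$, and makes the lift a smooth $O(R^{-1})\omega_0$-psh function on $\PP^N$. We use the same letter for a function and its lift. A function on $\Sigma_j^{\rm an}$ has \emph{size} at most $A$ if it is a difference of uniform limits of FS functions of degree $A$ that are bounded by $A$.

By \L ojasiewicz's inequality, a point of $X^j$ with $\rho_{Z_{j-1}}\ge cR$ and $|\Phi_d|\ge e^{-\eps R}$, where $\eps\ll c$, is within $e^{-c'R}$ of a unique point of $X^{j-1}$ with the same image under $\pi_d$. This defines a holomorphic map $\ret$.

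Call $z\in X^{j-1}$ \emph{generic} if $\pi_d(z)$ induces the Gauss norm over $\kappa$. Then $K$ embeds in $\cH$, and the complex linear section through $z$ specializes to $\Sigma_j\otimes\cH$. The fibre $\ret^{-1}(z)$ corresponds to one of finitely many residue tubes of $\Sigma_j\otimes\bar K$. The Galois group permutes these tubes transitively, because $Z_{j-1}$ has irreducible fibres. We divide the Monge-Amp\`ere operator $\MA$ of $\Sigma_j$ by their number.

The measures that we use on $X^{j-1}$ are $\nu^{j-1}$ and Monge-Amp\`ere measures of lifts from lower levels. Outside sets of small relative mass, they have densities $e^{O(R_{j-1})}$ over $\PP^d$, by the Jacobian estimate in Lemma \ref{subsol}. So sets of Lebesgue measure $e^{-\eps R}$ in $\PP^d$ can be ignored. As $\kappa$ has a countable dense subset, all $z$ are generic after we remove a set of relative mass $o(1)$.

For $j=0$, let $\Sigma_0$ be the complex fibre of $Z_0$ over $0$, and let $\nu_0=\lim\nu^0$. FS functions are given by the second formula in \eqref{FS} with $R=1$. The only ``fibre of $\ret$'' is $X^0$, with the measure $\nu^0$.

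\begin{Lem}\label{slice}
There are a nonzero measure $\nu_j$ on $\bigcup_r\Omega_j(r)$ and measures $\nu_z$ on the fibres of $\ret$ with the following properties.
\begin{enumerate}
\item For $j\ge1$, on each box, $\nu^j=R^{\sigma_j}\int\nu_z\,d\nu^{j-1}(z)$ up to mass $o(G_j)$.
\item Let $z$ be generic, $\Psi$ an FS function, and $T$ the curvature form of its lift. Let $(\mathfrak m_i,\mathfrak m)$ be $(\nu_z,\nu_j)$ or $(R^\delta T^\delta|_{\ret^{-1}(z)},\MA(\Psi))$. Then $\int\chi\,d\mathfrak m_i\to\int\chi\,d\mathfrak m$ for every continuous function $\chi$ of finitely many FS functions that is supported in $\Omega_j(r)$.
\item For every test function $g\ge0$ and $\eps>0$ there is $\tilde g\ge0$ on $\Sigma_j^{\rm an}$, whose size is bounded in terms of that of $g$, such that
\[
\Bigl|\lim\int\chi g\,d\mathfrak m_i-\int\chi\tilde g\,d\mathfrak m\Bigr|\le\eps\sup|\chi|
\]
for both pairs of measures and all such $\chi$.
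\end{enumerate}
\end{Lem}

\begin{proof}
\step{1}{Disintegration}
Let $j\ge1$. By Lemma \ref{volume} we need only work near the sources $W'\subset W$ of $Z_{j-1}$. There $\nu_W$ is $(1+o(1))\,\nu_{W'}\otimes dy\,d(\arg)$, with $\sigma_j$ free normal coordinates. Outside a set of small mass, the boundary coordinates on $W'$ and the Jacobian of $\pi_d\circ p$ on $W'$ are at least $e^{-o(R)}$.

Fix the normal coordinates. The implicit function theorem gives a change of coordinates on $W'$, $e^{-cR}$-close to the identity in $C^1$, after which $\ret\circ p$ is the projection to $W'$ followed by $p$. Since $p_*\nu_{W'}=\nu^{j-1}$ for every $W'$, this gives (1). The measure $\nu_z$ is the image of the sum, over all $W'$, of a probability measure on the fibre of $W'$ times $d(y/R)\,d(\arg)$.

Each component of that fibre carries a polyhedron of monomial valuations with weights $y/R$. Give this polyhedron Lebesgue measure, weighted by the mass of the component. The components for a given $W'$ have equal mass, so the resulting measure over $\bar K$ is Galois invariant. Let $\nu_j$ be the image in $\Sigma_j^{\rm an}$ of its part over one tube.

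\step{2}{Gauss points}
Let $K'\subset\cH$ contain $\bar K$ and have a countable dense subset. A tuple $\mathbf a$ in $\cH$ is a \emph{Gauss point} over $K'$ if the absolute value of every polynomial over $K'$ at $\mathbf a$ is that of its largest term. Up to mass $o(1)$, each $\mathfrak m_i$ is carried by points that are algebraic over $K(\mathbf a)$ for such an $\mathbf a$.

For $\nu_z$, take the free chart coordinates along the fibre. The points then induce the monomial valuations of Step 1. For $R^\delta T^\delta$, use Crofton's formula. It writes this measure as $m^{-\delta}$ times the average zero cycle of $\delta$ Gaussian combinations of the $e^{mRc_\beta/2}P_\beta$. Take their coefficients as $\mathbf a$. The image of this generic zero cycle is $m^\delta$ times the non-archimedean Monge-Amp\`ere measure. This proves (2).

These points are Zariski generic over $K$. Applying this to Jacobians, we see that after removing arbitrarily small mass, both $\mathfrak m_i$ have density $e^{O(R)}$ over the affine coordinate space $\C^\delta$ of the section.

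Let $K''$ be the field generated by $\bar K(\mathbf a)$ and such a point. The absolute value of $\cH$ induces the tensor norm on $K''\otimes_{\bar K}K'$. Indeed, the tensor norm is multiplicative \cite[Corollaire 3.14]{Po} and dominates the absolute value. The two agree on $\bar K(\mathbf a)\otimes K'$. After inverting that ring we have two absolute values on a field, one dominating the other, so they are equal.

Now expand the forms of an FS function over $K'$ in a nearly orthogonal $\bar K$-basis of the span of their coefficients. We get an FS function over $\bar K$ of the same degree, with the same bounds up to $\eps$. The two functions agree up to $\eps$ at all the points above.

\step{3}{Test functions}
By \eqref{cutoff}, the restriction of $g$ to the fibre is a difference of bounded $CR^{-1}\omega_0$-psh functions on the complex section. Let $\psi$ be one of them, with the potential of $CR^{-1}\omega_0$ added. We use Demailly's approximation \cite{De}. On the part of the section that is \'etale over $\C^\delta$, let $\mathcal B$ be the Bergman kernel for the weight $e^{-mR\psi}(1+|x|^2)^{-\delta-1}$.

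Let $\Theta$ be the minimal polynomial of a further general coordinate. By Lagrange interpolation, the product of an $L^2$ holomorphic function with $\Theta'$ is a polynomial of degree $O(m)$. Its coefficients are $e^{O(mR)}$ if the function has norm $1$. So the Hilbert space has dimension $O(m^\delta)$.

The Ohsawa-Takegoshi theorem gives $\mathcal B\ge ce^{mR\psi}$ on bounded sets. The dimension bound gives $\mathcal B\le e^{mR(\psi+\eps)}$ outside a set of measure $Cm^\delta e^{-mR\eps}$. By the density bound of Step 2, $\psi$ is therefore close in both measures to $(mR)^{-1}\log(\mathcal B|\Theta'|^2)$, for a large fixed $m$.

Subtract the potential again and truncate from below. We obtain an FS function over some $K'$, of bounded size. Descend to $\bar K$ by Step 2. Take the positive part of the difference of the two approximations, average it over the Galois group, and multiply by the number of tubes. This is $\tilde g$.

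For $j=0$, (2) is the continuity of the measures in $t$. They are uniformly absolutely continuous, so Step 3 applies with $R=1$, and no descent is needed.
\end{proof}

Let $E$ be the Monge-Amp\`ere energy, the primitive of $\MA$. We use its uniform differentiability.

\begin{Fac}[{\cite{BB} over $\C$; \cite{BGM}, \cite[\S2.4]{BJ2}}]\label{diff}
Given $\Lambda$ and $A$, there is $C$ with the following property. For each FS function $\Psi$ of degree $\Lambda$, each $g$ of size at most $A$ and each $0<c<1$, there is an FS function $\Psi'\le\Psi+cg$ of degree $\Lambda$ with
\[
E(\Psi')\ge E(\Psi)+c\int g\,\MA(\Psi)-Cc^2.
\]
\end{Fac}

Fix large numbers $M$ and $r$. Choose an FS function $\eta_j$ on the ambient space that is within $1$ of $-\sum_{m\text{ of level }j}\log\lambda_m$ wherever $|\log\lambda_Z|\le3r$ for all $Z$ of level $j$. This is possible because $-\log$ is convex and decreasing. For $j=0$ we take the degree corresponding to $\omega_0$, and we multiply $\MA$ by the constant $n!/(d_0!\,\delta_1!\cdots\delta_k!)$.

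Let $\Psi_j$ run through a maximizing sequence for
\[
E(\Psi_j)-\int_{\Omega_j(3r)}e^{\Psi_j}\nu_j,
\]
among the FS functions of the degree of $\eta_j$ for which $\tau_j=\Psi_j-\eta_j$ lies in $[-M,M]$. From now on, $o(1)$ refers to the limit taken first in $i$ and then along this maximizing sequence.

Let $\zeta$ be a smooth decreasing cutoff function, equal to $1$ up to $M-2$ and to $0$ from $M-1$ on. For $g\ge0$ of bounded size supported in $\Omega_j(2r)$, we have uniformly
\begin{equation}\label{EL}
\pm\int g\,\zeta(\pm\tau_j)\,\bigl(\MA(\Psi_j)-e^{\Psi_j}\nu_j\bigr)\le o(1).
\end{equation}
To see this, apply Fact \ref{diff} to $\pm g\zeta(\pm\tau_j)$. The function $\max(\Psi',\eta_j-M)$ is a competitor for small $c$, so the left side is at most $Cc+o(1)/c$.

We can choose the lifts so that $|\tau_j|\le M+2$ wherever $|\log\lambda_Z|\le3r$ at level $j$, on non-generic fibres too. For $j\ge1$, consider the compact set where $\tau_j\ge M+1$ in the corresponding region of the analytic fibre of $Z_j$ over $\kappa$. It does not meet the fibre over the Gauss point of $\PP^d$. By compactness there is a form $P(x_0,\dots,x_d)$ that is strictly smaller than its Gauss norm everywhere on this set. Add a large multiple of the normalized $\log|P|$ to $\Psi_j$, and take the maximum with $\eta_j-M$. Nothing changes on $\Omega_j(3r)$.

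\subsection{Products}

For lifts $\Psi_0,\dots,\Psi_k$, put
\[
\Psi=\sum_j\Psi_j-\sum_{j\ge1}a_j\log R_j,\qquad\omega_\Psi=(1+o(1))\omega_0+dd^c\Psi\ge0,
\]
and let $\mu_\Psi=\omega_\Psi^n/V$ and $\nu_\Psi=e^\Psi\nu/V$. The term $o(1)\omega_0$ does not affect the limits below, by Lemma \ref{mass}.

\begin{Lem}\label{product}
\leavevmode
\begin{enumerate}
\item Let the $\Psi_j$ be any FS functions. On continuous functions of FS functions that are supported in a box, $\mu_\Psi\to\bigotimes_j\MA(\Psi_j)$ and $\nu_\Psi\to\bigotimes_je^{\Psi_j}\nu_j$.
\item For the $\Psi_j$ chosen above, and test functions $g\ge0$ of bounded size supported in $Q(r)$,
\[
\pm\int g\prod_j\zeta(\pm\tau_j)\,(\mu_\Psi-\nu_\Psi)\le o(1).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
We prove the corresponding statements on $X^j$ by induction on $j$. The case $j=0$ follows from Lemma \ref{slice} and \eqref{EL}.

For $j\ge1$, write the current as $T'+T$, where $T$ comes from $\Psi_j$ and $T'$ from the lower levels. By Crofton's formula, $R^cT^c$ is an average of cycles of codimension $c$ and bounded degree. By Lemma \ref{mass}, the terms containing $T^c$ with $c>\delta$ have mass $o(V_j)$. The same lemma allows us to cut off the region $|\Phi_d|\le e^{-\eps R}$.

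Elsewhere, the potentials of $T'$ and $\ret^*T'$ differ by $O(e^{-c'R})$, because lifts from lower levels are $e^{O(R_{j-1})}$-Lipschitz. Integration by parts and Lemma \ref{mass} allow us to replace $T'$ by $\ret^*T'$, which has rank at most $d$. Thus
\[
\int g\,(T'+T)^{d_j}=\binom{d_j}{\delta}\int_{X^{j-1}}\Bigl(\int_{\ret^{-1}(z)}g\,T^\delta\Bigr)T'^{\,d}+o(V_j).
\]
By \eqref{cutoff} and B\'ezout's theorem, we also have:
\begin{equation}\label{fibremass}
\text{the mass of $R^\delta T^\delta$ in a box of a fibre is bounded in terms of }{\rm osc}\,\Psi_j,
\end{equation}
where the oscillation is taken on a slightly larger box. With Lemma \ref{slice}, this proves (1).

For (2), put $H(z)=R^\delta\int_{\ret^{-1}(z)}g\zeta(\pm\tau_j)T^\delta$. For generic $z$, Lemma \ref{slice}(3) and \eqref{EL} give
\[
\pm\Bigl(H(z)-\int g\zeta(\pm\tau_j)e^{\Psi_j}\nu_z\Bigr)\le o(1).
\]
So it suffices to show that the induction hypothesis applies to $H$.

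Use \eqref{cutoff} to write $g\zeta(\pm\tau_j)$ as a difference of two functions with compact support in the fibres, and integrate along the fibres. This writes $H=H_1-H_2$, where by \eqref{fibremass} the $H_l$ are bounded and
\[
dd^cH_l\ge-\pi_d^*(C\omega_{\PP^d}+\Xi),\qquad\Xi=C(\pi_d)_*(\beta_j\wedge R^\delta T^\delta).
\]
The positive closed current $\Xi$ has mass $O(1/R)$. Let $h$ be its potential, with supremum $0$, and put $h'=h+AR^{-1}\log|\Phi_d|$. For large $A$, the functions $\max(H_l+h',-C)$ extend across the region cut off above. They are potentials of bounded currents.

For each $\eps>0$ we have $|h'|\le\eps$ outside a set of Lebesgue measure $e^{-c\eps R}$. So the difference of these two functions agrees with $H$ up to $o(1)$ in both measures on $X^{j-1}$. Its positive part, cut off in a slightly larger box, is a test function of bounded size, as required.
\end{proof}

\subsection{Comparison with the K\"ahler-Einstein potential}

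Call a subset of $X_t$ \emph{negligible} if its mass for $V^{-1}(\theta/2+dd^ch)^n$ is $o(1)$, uniformly over $\theta/2$-psh functions $h$ with $|h|\le1$. By \eqref{cutoff}, a negligible subset of a box has mass $o(V)$ for every product of bounded currents of fixed size.

\begin{Prop}\label{splitting}
There is $M$ such that, for all $r_0$ and $\eps>0$ and all large $r$, the set $Q(r_0)\cap\{|\varphi-\Psi|>\eps\}$ is negligible. For fixed $\lambda>0$ this remains true, with the same $M$ and the same $\Psi_j$, if an ordinary $R_j$ is replaced by $\lambda R_j$ in the definitions of the lifts and of $\Psi$.
\end{Prop}

\begin{proof}
By Proposition \ref{potential}, $|\varphi-\Psi+\sum\tau_j|\le C_0$ on $Q(3r)$, with $C_0$ independent of $M$ and $r$. Put $C_1=2C_0+6$ and $\mu=\omega^n/V=e^{\varphi-\Psi}\nu_\Psi$. Let
\[
q=\sum_jq_j,\qquad q_j=c\sum_{m\text{ of level }j}\sqrt{1+\log^2\lambda_m},
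\]
with $c$ so small that $dd^cq\le\theta/2$. Fix $r_1$ with $\nu_j(\Omega_j(r_1))>0$ for all $j$.

\step{1}{The obstacles}
We claim that for large $M$, independent of $r$, the set $\Omega_j(r_1)\cap\{|\tau_j|\le M-C_1\}$ has $\nu_j$-mass bounded below. By \eqref{EL}, a slight enlargement of it then has $\MA(\Psi_j)$-mass bounded below.

Apply \eqref{fibremass} to $\max(\Psi_j,\eta_j+M-C_1-2)$. It bounds the $\MA(\Psi_j)$-mass of $\{\tau_j>M-C_1-1\}$ in $\Omega_j(r_1+1)$, independently of $M$. By \eqref{EL}, the set $\Omega_j(r_1)\cap\{\tau_j>M-C_1\}$ has $\nu_j$-mass $O(e^{-M})$.

For the lower obstacle, form $\Psi'$ from $\Psi_j$ and the $\eta_{j'}$, $j'\ne j$. Put $\varphi'=(\varphi-F-q)/2$. Then $\omega_0+dd^c\varphi'\ge\omega/2$, and $\varphi'-\Psi'=-\tau_j-q/2+O(1)$. For suitable $C$, the set $\{\varphi'-\Psi'>M-C\}$ contains $Q(r_1)\cap\{\tau_j<-M+C_1\}$. It is contained in $\{\tau_j<-M+C',\ q<C'\}$. Its $\mu_{\Psi'}$-mass is $O(e^{-M})$, by Lemma \ref{product}(1) and \eqref{EL}. By the comparison principle, so is its $\mu$-mass. Hence $\Omega_j(r_1)\cap\{\tau_j<-M+C_1\}$ has $\nu_j$-mass $O(e^{-M})$. This proves the claim, and we fix $M$.

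\step{2}{Upper bound}
Let $\eps$ be small, and put $E_S=Q(r)\cap\{\varphi-\Psi-\eps q>S\}$. For large $r$, the set $E_{-1}$ is relatively compact in $Q(r-1)$, by \eqref{proper}. Let $S_0$ be the infimum of those $S$ for which $E_S$ is negligible. We claim that $S_0\le C\eps$. Suppose not.

By Lemma \ref{product}(1), the functions $\tau_j+\eps q_j$ are independent in the limit under $\mu_\Psi$. Let $\iota_j$ be their essential infima. The definition of $S_0$ gives $\sum\iota_j\ge-S_0-C_0$, and Step 1 gives $\iota_j\le M-C_1+1$. On $E_{S_0-1}$ we have $\sum(\tau_j+\eps q_j)\le-S_0+C_0+1$. Hence, outside a set of $\mu_\Psi$-mass $o(1)$,
\[
\tau_j\le\iota_j+2C_0+2\le M-2\quad\text{on }E_{S_0-1},\text{ for all }j.
\]
So the factors $\zeta(\tau_j)$ in Lemma \ref{product}(2) can be ignored there.

For $h$ as in the definition of negligible sets, put
\[
\varphi_\eps=(1-\eps)\varphi+\eps(h-F-q)=\varphi-\eps q+O(\eps),\qquad g=(\varphi_\eps-\Psi-S)_+ ,
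\]
where $S=S_0-C'\eps$. The comparison principle and Lemma \ref{product}(2) give
\[
(1-\eps)^n\!\int g\,\mu+\frac{\eps^n}V\int g\,(\theta/2+dd^ch)^n\le\int g\,\mu_\Psi\le\int g\,\nu_\Psi+o(1)\le e^{-S+O(\eps)}\!\int g\,\mu+o(1).
\]
If $C\gg C'\gg1$, then $e^{-S+O(\eps)}\le(1-\eps)^n$, so the second integral is $o(V)$. Then $E_{S_0-\eps}$ is negligible, a contradiction.

\step{3}{Lower bound and rescaling}
Repeat Step 2 with the sets $\{\Psi-\varphi-\eps q>S\}$. Use the independence of the functions $-\tau_j+\eps q_j$ under $\nu_\Psi$. Compare $\varphi$ with $(1-\eps)\Psi+\eps(h-F-q)$, and use the lower sign in Lemma \ref{product}(2). It follows that these sets are negligible for $S\ge C\eps$, where $C$ now depends on $M$. As $q$ is bounded on $Q(r_0)$, the first assertion follows.

If $j$ is ordinary, then $K$ is trivially valued, and $\nu_j$ comes from Lebesgue measures on cones. So $\Sigma_j$, $\nu_j$ and the variational problem are unchanged when $R_j$ is replaced by $\lambda R_j$. The constant $C_0$ and the conclusion of Step 1 are also unchanged. So Steps 2 and 3 apply to the new lifts.
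\end{proof}

\subsection{Proof of Proposition \ref{lipschitz}}

Fix a large metric ball around $x$ that contains $x'$. By Proposition \ref{coarse} it lies well inside some $Q(r_0)$.

Let $j$ be ordinary, and let $\Psi_j^\lambda$ be the lift of $\Psi_j$ with $\lambda R_j$ in place of $R_j$. Up to $o(1)$,
\[
\lambda\Psi_j^\lambda=\max_\beta\Bigl(\lambda c_\beta+\frac1{mR_j}\log\frac{|P_\beta|^2}{\|x\|^{2m\Lambda}}\Bigr).
\]
The right side is jointly convex in $\lambda$ and the logarithms, and increasing in the logarithms. So its minimum $H_j$ over a compact interval $\mathcal I$ of $\lambda$ is $o(1)\omega_0$-psh. This is an instance of Kiselman's minimum principle. We may smooth $H_j$ slightly.

Apply Proposition \ref{splitting} to a fine finite grid in $\mathcal I$, and use convexity in $\lambda$. Outside a negligible set, we get $\Psi_j^\lambda=\Psi_j+a_j\log\lambda+O(\eps)$ for all $\lambda\in\mathcal I$. Everywhere on $Q(r_0)$ the same holds with error $O(M)$. Now
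\[
\min_{\lambda>0}\lambda(\Psi_j+a_j\log\lambda)=-a_je^{-1-\Psi_j/a_j}.
\]
Choose $\mathcal I$ large in terms of $r_0$ and $M$, and put $u_j=\log(-eH_j/a_j)$. Then $-a_ju_j=\Psi_j+O(\eps)$ outside a negligible set. Everywhere on $Q(r_0)$,
\begin{equation}\label{uj}
\Bigl|u_j-\frac1{a_j}\sum_{m\text{ of level }j}\log\lambda_m\Bigr|\le C,\qquad-dd^cu_j\ge du_j\wedge d^cu_j-o(1)\omega_0,
\end{equation}
with $C$ independent of $r_0$.

Form $\hat\Psi$ from $\Psi$ by replacing each ordinary $\Psi_j$ by $-a_ju_j$. Let $u=\sum c_ju_j$ with $\sum c_j^2/a_j=1$. By \eqref{uj}, $du\wedge d^cu\le\omega_{\hat\Psi}$, and therefore
\begin{equation}\label{grad}
n\,du\wedge d^cu\wedge\omega_{\hat\Psi}^{n-1}\le\omega_{\hat\Psi}^n.
\end{equation}

The function $g=\varphi-\hat\Psi$ is a difference of potentials of bounded currents, with bounds independent of $\eps$ and $r$. It is $O(\eps)$ outside a negligible set. Integration by parts shows that $dg\wedge d^cg$, wedged with any $n-1$ bounded currents, has mass $O(\eps)V$ on a smaller box.

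Multiply \eqref{grad} by a Lipschitz function $\chi\ge0$ supported in our metric ball. Replace the factors $\omega_{\hat\Psi}$ by $\omega$ one at a time, integrating $dd^cg$ by parts once. The forms $d\chi\wedge d^c\chi$, $du\wedge d^cu$ and $\pm dd^cu$ are dominated by bounded currents. So Cauchy-Schwarz gives
\begin{equation}\label{weakgrad}
\int\chi|\nabla u|^2\omega^n\le2\int\chi\,\omega^n+O(\sqrt\eps)\,V.
\end{equation}

Cut $u$ off near the boundary of the ball, and apply the heat semigroup $P_c$ for a short time $c$. The Bakry-\'Emery inequality gives $|\nabla P_cu|^2\le e^{2c}P_c|\nabla u|^2$. Unit balls have volume $\asymp V$, so by the Li-Yau estimates $V$ times the heat kernel is uniformly Lipschitz, with Gaussian decay. Use it as $\chi$ in \eqref{weakgrad}.

Letting first $\eps$ and then $c$ tend to $0$, we find that $|\nabla P_cu|\le\sqrt2+o(1)$ along a minimizing geodesic from $x$ to $x'$. By \eqref{uj} and Proposition \ref{coarse}, $P_cu$ differs there from $\sum_j(c_j/a_j)\sum_m\log\lambda_m$ by a constant independent of $r_0$. Optimizing over the $c_j$ proves the proposition. \qed

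\section{Gromov-Hausdorff convergence}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $T=T_i$. Define the $y_\alpha$ globally by Hermitian metrics, scaled so that the sets $\{y_\alpha>1\}$ are thin tubes. The functions $\xi_\alpha=\min(1,T^{-1}\log^+y_\alpha)$ map the fibre of $\cY$ continuously to the cube complex. The image lies within $o(1)$ of $\Delta(\ell)$. The charts show that every point of $\Delta(\ell)$ is a limit of images. By \eqref{monomial}, $v/T=\bar v(\xi)+o(1)$.

So it suffices to prove the following. If $\xi(x)\to\xi$ and $\xi(x')\to\xi'$, then $\dKE(x,x')/T$ tends to the distance between the images of $\xi$ and $\xi'$ in $\Gamma(\ell)$.

\step{1}{The case $\xi=\xi'$}
Let $W$ be the stratum given by the support of $\xi$. Its fibre over $0$ is compact and connected. Cover it by finitely many charts. The overlaps along this fibre contain sequences with limit $\xi$, so we may assume that $x$ and $x'$ lie in one chart.

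Join them by a straight segment in $y$, and then move the arguments and the other coordinates. Each $\xi_\alpha$, computed in the chart, is monotone on this path. So the path splits into $o(T)$ pieces on which $v$ has bounded oscillation. Proposition \ref{coarse} gives $\dKE(x,x')=o(T)$.

\step{2}{Upper bound}
A piecewise linear path in $\Gamma(\ell)$ lifts to one in $\Delta(\ell)$, after inserting segments in fibres of $\bar v$. So we may assume that $\xi$ and $\xi'$ lie in one cell, and we must bound the limit by $|\bar v(\xi)-\bar v(\xi')|/\sqrt2$.

Work in a chart, and choose dependent coordinates with $\xi_\alpha=\ell_b$ on the cell. Fix the free coordinates with $\xi_\alpha\equiv0$, and put $y_\alpha=e^{T\xi_\alpha}$ for the others. Consider a thin tube of segments parallel to $\mathbf c=\xi'-\xi$. After a small perturbation of the ends, the moving $\xi_\alpha$ are distinct in the tube, and differ from $0$, $1$ and the $\ell_b$. By the argument of Step 1, the perturbation changes $\dKE/T$ by a small amount. Let $n_\alpha$ be the number of $m$ with $\bar v_m=\xi_\alpha$ in the tube.

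Let $\bar\varphi$ be the mean of a local potential of $\omega$ over the arguments of the moving coordinates. By Proposition \ref{potential}, $\bar\varphi/T\to-\sum n_\alpha\xi_\alpha$ uniformly, up to a constant. On directions with fixed arguments, the mean of the Riemannian metric is $\frac12\sum\bar\varphi_{y_\alpha y_\beta}dy_\alpha dy_\beta$. So the mean squared speed of the segments, for $\dKE/T$, is
\[
\frac1{2T^2}\,\partial_{\mathbf c}^2\bar\varphi-\frac1{2T}\sum_\alpha c_\alpha^2\,\frac{\partial\bar\varphi}{\partial\xi_\alpha}.
\]
This nonnegative function tends, as a distribution, to $\frac12\sum n_\alpha c_\alpha^2=\frac12|\bar v(\xi)-\bar v(\xi')|^2$. By Fubini and Cauchy-Schwarz, some segment has at most the required length, up to an arbitrarily small error.

\step{3}{Lower bound}
Let $\gamma_i$ be minimizing geodesics from $x$ to $x'$, with unit speed for $\dKE/T$. By Proposition \ref{coarse}, $v\circ\gamma_i/T$ converges uniformly to a Lipschitz path $\bar\gamma$. The map $\bar v$ has finite fibres on $\Gamma(\ell)$, so connected sets with small image have small diameter. Hence the images of the $\gamma_i$ converge to a continuous lift of $\bar\gamma$ to $\Gamma(\ell)$. As $\bar v/\sqrt2$ is isometric on each of the finitely many cells, it remains to show that $|\bar\gamma'|\le\sqrt2$ almost everywhere.

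Let $\mathcal S$ be the finite set consisting of $0$ and the limits of $T^{-1}\log R$ for special $R$. For a time $c$, let $\Pi$ be the orthogonal projection onto the vectors $\mathbf b$ such that
\[
b_m=b_{m'}\ \text{ if }\bar\gamma_m(c)=\bar\gamma_{m'}(c),\qquad b_m=0\ \text{ if }\bar\gamma_m(c)\in\mathcal S.
\]
For almost every $c$ we have $\bar\gamma'(c)=\Pi\bar\gamma'(c)$. Take an interval around $c$ so short that distinct values among the $\bar\gamma_m(c)$ and $\mathcal S$ stay apart. For every sequence $z$ on the corresponding arcs of the $\gamma_i$, we then have $\Pi=\Pi\,\Pi_z$.

Fix $\eps>0$. We claim that there is $A_0$ such that, for almost all $i$, every point $z$ of the arc admits an integer $1\le A\le A_0$ with
\[
|\Pi(v(z)-v(z'))|\le(\sqrt2+\eps)A\qquad\text{whenever }\dKE(z,z')\le A.
\]
Otherwise there is a sequence $z$ for which every fixed $A$ fails, contradicting Proposition \ref{lipschitz}. Moving along the arc in such steps shows that $\Pi\bar\gamma$ is $(\sqrt2+\eps)$-Lipschitz near $c$. This proves the convergence.

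Finally, any $\ell$ is realized by taking $L_b=\max(e^{\ell_bT},T)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{precompact}]
The moduli space of stable varieties of given dimension and volume is projective, and a finite cover of it carries a family \cite{Ko3}. Lift the sequence to this cover. Take a minimal closed subset that contains infinitely many terms, and apply Fact \ref{ALT} over it. A subsequence then lifts to points $t_i\in B\setminus D$ that converge to some $0\in B$.

If $X_0$ is klt, then $v$ is bounded, so the diameters are bounded by Proposition \ref{coarse}. In this non-collapsed case the limit is identified with $X_0$ in \cite{SSW}. Otherwise $T_i=T(t_i)\to\infty$, and Theorem \ref{main} applies to a subsequence. The function $\bar v_n$ takes both values $0$ and $1$, so $\Gamma(\ell)$ is not a point and can be rescaled.
\end{proof}

\begin{proof}[Proof of Corollary \ref{onepar}]
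Here $T(t)=\log\log|t|^{-1}+O(1)$, and this is unaffected by finite base change. So every sequence $t_i\to0$ has the limit $\Gamma(1)$.

The hulls of the $W_c(\xi)$ form a chain of centres in $X_0$, along which $d$ increases strictly. The point $\bar v(\xi)$ is a convex combination of the corresponding vectors $(1_{Z\subset N_m})_m$. This gives the simplices and the lengths \eqref{edge}. Under specialization a hull can only shrink, and then $d$ drops. So the chain is locally constant on the fibres of $\bar v$.

Let $Z^\circ$ be the complement in $Z$ of the smaller centres. Then $p^{-1}(Z^\circ)$ is connected, so the strata with hull $Z$ are connected by incidence. Hence $Z$ gives exactly one vertex.
\end{proof}

\section{Examples and comparison with dual complexes}\label{sec:ex}

\begin{Ex}[Curves]
For $n=1$ both $N_1$ and $N_2$ are the locus of nodes. The polyhedron $\Gamma(\ell)$ is the dual graph of $X_0$, in which a node with local equation $xy=\epsilon$ gives an edge of length $2\lim T_i^{-1}\log\log|\epsilon|^{-1}$. Edges of length zero are contracted. So Theorem \ref{main} contains both directions of the classification of graphs in \cite[Theorem 2.4]{Od}.
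\end{Ex}

\begin{Ex}[Normal crossings]
Let $B$ be a curve, $\cX$ smooth, and $X_0$ a simple normal crossing divisor. Every stratum is its own source. So $\Gamma$ is the dual complex of $X_0$ with its cubical subdivision, and every cube is a Euclidean unit cube.
\end{Ex}

\begin{Ex}[Isolated singularities]
Let $B$ be a curve, and let $X_0$ be normal with isolated singularities. Then $\Gamma$ is a star with one leg for each non-klt point. The leg has length $\sqrt{n-s/2}$, where $s$ is the dimension of the source. For surfaces this is $\sqrt{3/2}$ at a simple elliptic singularity and $\sqrt2$ at a cusp.

For a smoothing of a cusp, the dual complex of a dlt model has dimension $2$, whereas $\Gamma$ is a graph. So the limit in Odaka's conjecture cannot in general be the dual complex itself, and the contraction in the definition of $\Gamma(\ell)$ is necessary.
\end{Ex}

\end{document}
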